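\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Finite generation of cohomology for cyclotomic Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{complex reflection groups, Iwahori-Hecke algebras, Ariki-Koike algebras, cyclotomic Hecke algebras, BMR freeness, Hochschild cohomology, support varieties, Brillouin zones}
\subjclass[2020]{Primary~20C08, Secondary~16E40, 20F55}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\HA}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\HH}{HH}
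\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rad}{rad}

\begin{document}

\begin{abstract}
We prove that the Hecke algebra of a complex reflection group has finitely generated Hochschild cohomology, over any commutative noetherian ring and for all invertible parameters. In rank $r$ we construct classes of degrees $2,4,\dots,2r$ over which the cohomology of every finite bimodule is finitely generated. This extends the Evens-Venkov theorem for finite groups and Linkelmann's theorem for classical types in characteristic zero. The proof starts from the Brou\'e-Malle-Rouquier freeness theorem and needs no further case analysis.
\end{abstract}

\maketitle

\section{Introduction}
Brou\'e-Malle-Rouquier (BMR, for short) attached a Hecke algebra $\HA$ to every finite complex reflection group $W$~\cite{BMR}. These cyclotomic Hecke algebras include the Iwahori-Hecke algebras of finite Coxeter groups and the Ariki-Koike algebras. The guiding expectation is that $\HA$ behaves like the group algebra of a finite group at every value of its parameters. Two parts of this expectation are now established. First, $\HA$ is free of rank $|W|$; the last cases $G_{17},G_{18},G_{19}$ are due to Tsuchioka~\cite{Tsu}. Second, $\HA$ is a symmetric algebra; the proof was recently completed in~\cite{CCPP}.

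A third basic property of group algebras is the theorem of Evens and Venkov that their cohomology is finitely generated~\cite{Eve,Ven}. It controls the growth of syzygies and underlies the theory of support varieties. It is not a formal consequence of the first two properties. For instance, $\mathbb{C}[x,y,z]/(xy,yz,zx,x^2-y^2,y^2-z^2)$ is a symmetric algebra and a flat degeneration of $\mathbb{C}[\mathbb{Z}/5]$, but the Betti numbers of its simple module grow exponentially.

For Hecke algebras, the best general results that we know concern a field of characteristic zero, one parameter $q$, and the types $A$, $B$, $D$, with $q$ not of even order in the last two. In these cases Benson-Erdmann-Mikaelian computed the cohomology of the trivial module~\cite{BEM}, Linkelmann proved that the Hochschild cohomology is finitely generated~\cite{Lin}, and Nakano-Xiang studied support varieties~\cite{NX}. Here we remove the restrictions on the group, the parameters and the characteristic.

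\begin{Thm}\label{main}
Let $W$ be a complex reflection group of rank $r$ and let $\HA$ be its Hecke algebra over a commutative noetherian ring $k$, with any invertible parameters. There are classes $c_i\in\HH^{2i}(\HA)$, $1\leq i\leq r$, such that the following are finitely generated modules over $k[c_1,\dots,c_r]$.
\begin{enumerate}
\item $\HH^{\ast}(\HA,M)$, for every finite $\HA$-bimodule $M$.
\item $\Ext^{\ast}_{\HA}(N,M)$, for all finite $\HA$-modules $N,M$ with $N$ projective over $k$.
\end{enumerate}
In particular, $\HH^{\ast}(\HA)$ is a finitely generated $k$-algebra.
\end{Thm}

Thus, over a field, every $\HA$ satisfies the finiteness hypotheses of the theory of support varieties in~\cite{EHSST}, and every finite module has complexity at most $r$ (see \S\ref{conseq}). As far as we know, Theorem \ref{main} is new already for the Hecke algebras of the symmetric groups in positive characteristic and for the Ariki-Koike algebras over $\mathbb{C}$. Since every finite group embeds in a symmetric group, it contains the Evens-Venkov theorem by Shapiro's lemma.

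The classical proofs use a coproduct or an action of the group on a space, and $\HA$ comes with neither. Our main step shows that the cochain complex of one particular $W$-space, the unit sphere $\Sigma\cong S^{2r-1}$ of the reflection representation, nevertheless deforms together with $\HA$. Triangulate $\Sigma/W$ so that the image of every intersection of reflecting hyperplanes is a subcomplex. For a simplex $\sigma$, let $\HA_\sigma$ be the Hecke algebra of the stabilizer of a point above the interior of $\sigma$.

\begin{Thm}\label{sphere}
Let $r\geq1$. For every $\HA$-module $M$ there is an exact sequence, natural in $M$,
\[
0\to M\to C^0(M)\to\cdots\to C^{2r-1}(M)\to M\to 0,\qquad
C^j(M)=\bigoplus_{\dim\sigma=j}\Hom_{\HA_\sigma}(\HA,M).
\]
\end{Thm}

For Coxeter groups, complexes attached to the real sphere $S^{r-1}$ were constructed in~\cite{Kat,Mat,LS} from the length function of $W$. We replace that function by the Euclidean length of paths, using Birkhoff's method of curve shortening, and we replace chambers by the Brillouin zones of crystallography. Straight paths were used to generate braid-like groups in~\cite{AB}, and Morse theory on path spaces was related to Hecke algebras in~\cite{HKTY}. We also need the freeness of $\HA$ over its parabolic subalgebras (see~\cite{CC}), so we include a proof. The passage from Theorem \ref{sphere} to Theorem \ref{main} adapts two classical ideas: Grothendieck's construction of cycle classes by local cohomology, and induction on isotropy groups as in Quillen's work~\cite{Qui}.

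The proof gives a system of parameters for the cohomology, possibly redundant. It does not give a presentation of the cohomology ring.

\medskip

\noindent{\bf Notations and Conventions.} Throughout, $V$ is a Hermitian vector space of dimension $n$, and $W\subseteq U(V)$ is a finite group generated by reflections, of order $g$ and of rank $r=n-\dim V^W$. We write $\pi:V\to X=V/W$ for the quotient map. For a subset $Z$ of $V$ (resp. $X$), $Z^{\circ}$ is its part outside the reflecting hyperplanes (resp. their images).

For each reflecting hyperplane $A$ we fix a monic polynomial $f_A\in k[T]$ whose degree is the order of the pointwise stabilizer of $A$, with $f_{wA}=f_A$. Invertibility of the parameters means that $f_A(0)\in k^{\times}$. The algebra $\HA$ is the quotient of $k\pi_1(X^{\circ})$ by the relations $f_A(s)=0$, where $s$ is a meridian around $\pi(A)$. By Steinberg's theorem, the stabilizer $W_p$ of $p\in V$ is generated by reflections. Its Hecke algebra, formed with the same polynomials, is $\HA_p$.

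Modules are left modules, bimodules are $k$-central, and ``finite'' means finitely generated over $k$. Paths are rectifiable. For standard facts on sheaf cohomology we refer to~\cite[Chapters II, III, VIII]{KS}.

\section{Birkhoff's curve shortening}
The following is the only result on Hecke algebras that our proofs assume.

\begin{Thm}[BMR freeness]\label{free}
$\HA$ is a free $k$-module of rank $|W|$.
\end{Thm}

For irreducible $W$ and generic $f_A$, this is the combined work of Ariki, Ariki-Koike, Brou\'e-Malle, Chavli, Marin, Marin-Pfeiffer and Tsuchioka (see~\cite{Tsu}, and~\cite[\S2]{Mar} for the choice of the base ring). The general case follows by tensor products and base change.

\subsection{Modules as local systems}
Let $\CC=\CC(W)$ be the category of local systems of $k$-modules on $X^{\circ}$ whose monodromy satisfies the relations $f_A(s)=0$. For $M\in\CC$ and $x\in V^{\circ}$, let $M(x)$ be the fiber at $\pi(x)$. The functor $M\mapsto M(x)$ identifies $\CC$ with the category of $\HA$-modules. It is represented by an object $P_x$, which corresponds to the regular module. The fiber $P_x(y)$ is spanned by the paths in $X^{\circ}$ from $\pi(x)$ to $\pi(y)$, or equivalently by the paths in $V^{\circ}$ from $x$ to a point of $Wy$. It is free of rank $g$ by Theorem \ref{free}.

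An open ball $D$ with center $p$ is \emph{small} if it meets only those reflecting hyperplanes that contain $p$, and $wD\cap D=\emptyset$ for $w\notin W_p$. Then $\pi(D)=D/W_p$ is open both in $X$ and in $V/W_p$, and the inclusion $\pi(D)^{\circ}\subseteq(V/W_p)^{\circ}$ is a homotopy equivalence that preserves meridians. Restriction to $\pi(D)^{\circ}$ therefore defines a functor $\Res_p:\CC(W)\to\CC(W_p)$. For a base point in $D^{\circ}$, it is restriction along the natural homomorphism $\HA_p\to\HA$.

\subsection{Segments}
\begin{Def}
A pair $(x,y)\in V^{\circ}\times V^{\circ}$ is general if the $g$ straight segments $[x,wy]$, $w\in W$, lie in $V^{\circ}$. We call them the segments of $(x,y)$.
\end{Def}

For fixed $x$, the points $y$ with $(x,y)$ general form a dense open set.

\begin{Prop}\label{segments}
Let $(x,y)$ be general.
\begin{enumerate}
\item The segments of $(x,y)$ form a basis of $P_x(y)$.
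\item In $P_x(y)$, a path of length $\ell$ is a linear combination of segments of length at most $\ell$.
\end{enumerate}
\end{Prop}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Put
\[
\rho(x,y)=\min_{z\in V^W}(|x-z|+|z-y|).
\]
Then $|x-wy|\leq\rho(x,y)$, with equality exactly when $[x,wy]$ meets $V^W$.

\emph{Step 1: (2) holds for $\ell<\rho(x,y)$.} Call a path bad if it violates (2). Suppose that the infimum $\ell_0$ of the lengths of bad paths is less than $\rho(x,y)$. Choose bad paths $\gamma_i:[0,1]\to V^{\circ}$ of constant speed whose lengths tend to $\ell_0$. After passing to a subsequence, they have a common endpoint and converge uniformly to an $\ell_0$-Lipschitz path $\gamma$. This path avoids $V^W$.

Fix $0<t<1$ and a small ball $D$ around $p=\gamma(t)$. Take $0<\delta<\min(t,1-t)$ with $\ell_0\delta$ less than the radius of $D$, and put $a=\gamma(t-\delta)$, $b=\gamma(t+\delta)$. For large $i$ the arc $\gamma_i|_{[t-\delta,t+\delta]}$ lies in $D^{\circ}$. By inserting detours whose lengths tend to $0$, we can make its ends a general pair for $W_p$. The rank of $W_p$ is less than $r$, so we may expand this arc by (1) for $W_p$. This writes $\gamma_i$ as a linear combination of paths of length at most
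\[
(1-2\delta)\ell_0+\max_{w\in W_p}|a-wb|+o(1).
\]
If the maximum were less than $2\delta\ell_0$, then for large $i$ none of these paths would be bad, and neither would $\gamma_i$. Hence $|a-wb|=2\delta\ell_0$ for some $w\in W_p$. The path given by $\gamma$ on $[t-\delta,t]$ and by $w\gamma$ on $[t,t+\delta]$ is $\ell_0$-Lipschitz, so it must be affine of speed $\ell_0$.

It follows that $\gamma$ is locally affine wherever it lies in $V^{\circ}$, in particular near its ends, and that it has finitely many corners. We straighten the corners one after another by the elements $w$ just found. The result is a segment of $(x,y)$ with the same image in $X$ as $\gamma$. Since $(x,y)$ is general, $\gamma$ lies in $V^{\circ}$, and so it is itself a segment, of length $\ell_0$. For large $i$ the path $\gamma_i$ is homotopic to $\gamma$ in $V^{\circ}$ and hence is not bad. This is a contradiction.

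\emph{Step 2: the segments span $P_x(y)$.} If $r=1$, then $\HA=k[T]/(f_A)$, and the segments are the products of one path with $g$ consecutive powers of $T$. They span because $T$ is invertible.

Let $r\geq2$ and fix $x$. Let $Y\subseteq V^{\circ}$ be the set of those $y$ for which no $[x,wy]$ meets $V^W$. It is open and $W$-stable, and its complement in $V^{\circ}$ lies in finitely many real subspaces of codimension $2r-1\geq3$. For $(x,y)$ general, let $Q(y)$ be the span of its segments. Every point of $Y$ is the center of a ball in $Y$ on which
\[
|x-wy_1|+|y_1-y_2|<\rho(x,y_2)\qquad\text{for all }w\in W.
\]
If $(x,y_1)$ and $(x,y_2)$ are general, with $y_1,y_2$ in this ball, then Step 1 shows that transport along $[y_1,y_2]$ identifies $Q(y_1)$ with $Q(y_2)$. Thus $Q$ extends to a local subsystem of $P_x$ on $Y/W$. Since $\pi_1(Y/W)\to\pi_1(X^{\circ})$ is onto, $Q(y)$ is stable under $\pi_1(X^{\circ})$. It contains one path, and so it contains all paths.

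Now (1) follows, since $P_x(y)$ is free of rank $g$. For $\ell\geq\rho(x,y)$, (2) follows from (1).
\end{proof}

\subsection{A filtration by length}
For $x\in V^{\circ}$ and $y\in V$, let $d_1\leq\dots\leq d_g$ be the numbers $|x-wy|$, $w\in W$, in increasing order. Put $d_0=-\infty$ and $d_{g+1}=\infty$.

\begin{Def}
We call $j\in\{0,\dots,g\}$ a gap of $(x,y)$ if $d_j<d_{j+1}$. If moreover $y\in V^{\circ}$, we let $F_j(x,y)\subseteq P_x(y)$ be the span of the paths of length less than $d_{j+1}$.
\end{Def}

\begin{Lem}\label{flag}
The submodule $F_j$ is locally constant on the open set of pairs in $V^{\circ}\times V^{\circ}$ that have $j$ as a gap. At a general pair it has the $j$ shortest segments as a basis.
\end{Lem}

\begin{proof}
The second claim is Proposition \ref{segments}. Around a given pair take a product of balls in $V^{\circ}\times V^{\circ}$ whose radii are much smaller than $d_{j+1}-d_j$, and identify the modules $P_x(y)$ on it by transport. If $(x',y')$ is a general pair in this set and $(x,y)$ is any pair in it, the $j$ shortest segments of $(x',y')$ become paths of length less than $d_{j+1}(x,y)$. So all general pairs give the same submodule $F$, and $F\subseteq F_j(x,y)$. Conversely, a path of length less than $d_{j+1}(x,y)$ satisfies the corresponding inequality at every general pair close enough to $(x,y)$. Hence it lies in $F$.
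\end{proof}

In particular, if $i<j$ are gaps, then $F_i\subseteq F_j$ and $F_j/F_i$ is free of rank $j-i$.

\section{Proof of Theorem \ref{sphere}}
\subsection{The sheaf $\EE(P,M)$}\label{sheaf}
For $P,M\in\CC$, let $\EE(P,M)$ be the sheaf on $X$ whose sections over $U$ are the homomorphisms of local systems $P|_{U^{\circ}}\to M|_{U^{\circ}}$. Its stalk at $\pi(p)$ is $\Hom(\Res_pP,\Res_pM)$. It is locally constant on the image of each set of points with a given stabilizer.

Let $U$ be $X$ or the image of a small ball. Then $U$ is a cone, and away from the vertex the sheaf is pulled back from the base of the cone. Hence $\Gamma(U,\EE(P,M))$ is the stalk at the vertex, and
\begin{equation}\label{cone}
\Ho^q(U,\EE(P,M))=0\quad(q>0),\qquad
\Ho^{\ast}_{\{0\}}(X,\EE(P,M))=\Ho^{\ast}_c(X,\EE(P,M)).
\end{equation}

\begin{Prop}\label{crucial}
Assume $V^W=0$, and let $P\in\CC$ be finite and projective. Then $\Ho^q_{\{0\}}(X,\EE(P,M))=0$ for $q\neq2n$, and there is an isomorphism
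\[
\theta:\Hom(P,M)\xrightarrow{\sim}\Ho^{2n}_{\{0\}}(X,\EE(P,M)).
\]
It is natural in $P$ and $M$, and compatible with unitary isomorphisms of the data $(V,W,(f_A))$.
\end{Prop}

Proposition \ref{crucial} implies Theorem \ref{sphere} as follows. We may assume $V^W=0$. Fix $x\in V^{\circ}$ and put $\FF M=\EE(P_x,M)$. The endomorphisms of $P_x$ make this a sheaf of $\HA$-modules, with global sections $M$ and stalks $\Hom_{\HA_p}(\HA,M)$. The simplicial cochain complex of $\FF M$ on $\Sigma/W$ has terms $C^j(M)$, and it represents $R\Gamma(X\setminus\{0\},\FF M)$. By \eqref{cone}, Proposition \ref{crucial} and the exact sequence of local cohomology, its cohomology is $M$ in degrees $0$ and $2r-1$ and vanishes otherwise.

The rest of this section proves Proposition \ref{crucial}. In \S\ref{zones} we do not assume $V^W=0$.

\subsection{Brillouin zones}\label{zones}
Fix $x\in V^{\circ}$. For $1\neq w\in W$ define the real linear form $\lambda_w(y)=\RE\langle y-wy,x\rangle$. Then $\lambda_w(y)<0$ if and only if $|x-wy|<|x-y|$. Note that $\lambda_w(x)>0$.

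\begin{Def}
Put $\nu(y)=\#\{w\neq1\mid\lambda_w(y)<0\}$. For $0\leq j<g$, put
\[
B_j=\{y\in V\mid\nu(y)=j\},\qquad
B_j^{\ast}=\{y\in B_j\mid\lambda_w(y)\neq0\text{ for all }w\neq1\}.
\]
\end{Def}

The sets $\{\nu\leq j\}$ are closed, so $B_j$ is locally closed. The set $B_j^{\ast}$ is open and contained in $V^{\circ}$. For $y\in B_j^{\ast}$ we have $|x-y|=d_{j+1}$, and both $j$ and $j+1$ are gaps. Thus $F_{j+1}/F_j$ is a local system on $B_j^{\ast}$, free of rank one.

If $p\in B_j$ and $D$ is a sufficiently small ball around $p$, then
\begin{equation}\label{convex}
D\cap B_j^{\ast}=\{y\in D\mid\lambda_w(y)>0\text{ whenever }\lambda_w(p)=0\}.
\end{equation}
This set is convex, and it contains $p+\eta(x-p)$ for all small $\eta>0$.

Now fix a $W$-orbit $O\subseteq V$. The pairs $(x,p)$, $p\in O$, all have the same gaps, which we call the gaps of $O$. They are $g$ and the values of $\nu$ on $O$. Take small balls $D_p$ of equal radius around the points $p\in O$, so that \eqref{convex} holds and the gaps of $O$ persist on them. Let $U$ be their common image in $X$. By Lemma \ref{flag}, each gap $m$ of $O$ gives a local subsystem $F_m$ of $P_x|_{U^{\circ}}$.

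For each $p\in O$ choose a point $y_p\in D_p\cap B^{\ast}_{\nu(p)}$ at which $d_1,\dots,d_g$ are distinct. Choose also $e_p\in F_{\nu(p)+1}(x,y_p)$ lifting a generator of $F_{\nu(p)+1}/F_{\nu(p)}$.

\begin{Lem}\label{local}
For each gap $m$ of $O$, the local system $F_m$ is free over the Hecke algebra of the stabilizer, with basis $\{e_p\mid\nu(p)<m\}$. In particular, $\HA$ is a free left $\HA_p$-module, and $\varphi\mapsto(\varphi(e_p))_p$ is an isomorphism
\[
\Gamma(U,\EE(P_x,M))\xrightarrow{\sim}\bigoplus_{p\in O}M(y_p).
\]
\end{Lem}

\begin{proof}
There are $m/|W_p|$ points $p\in O$ with $\nu(p)<m$. By Theorem \ref{free} for $W_p$, the free module on these elements has $k$-rank $m$, as does $F_m$. It is therefore enough to show that they generate $F_m$. We use induction on $m$, the case $m=0$ being trivial.

Fix $0<\eta<1$ with $p+\eta(x-p)\in D_p\cap B^{\ast}_{\nu(p)}$ for all $p\in O$. Take a general pair $(x,y)$ with $y$ very close to $O$. The fiber $F_m(x,y)$ is spanned by the segments $[x,y']$ with $y'\in Wy$ close to some $p\in O$ with $\nu(p)<m$. Cut such a segment at $y''=y'+\eta(x-y')$, which lies in the open set $D_p\cap B^{\ast}_{\nu(p)}$.

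The first piece $[x,y'']$ has length $d_{\nu(p)+1}(x,y'')$, so it belongs to $F_{\nu(p)+1}(x,y'')$. Modulo $F_{\nu(p)}$, it is thus a multiple of the transport of $e_p$ inside the convex set \eqref{convex}. The second piece $[y'',y']$ is a path in $D_p^{\circ}$. Hence $[x,y']$ lies in the local subsystem of $P_x|_{U^{\circ}}$ generated by $F_{\nu(p)}$ and $e_p$. The induction hypothesis applies to $F_{\nu(p)}$. Since $U^{\circ}$ is connected, generation at one fiber suffices.
\end{proof}

\subsection{Proof of Proposition \ref{crucial}}
By \eqref{cone} we may use cohomology with compact supports. We first take $P=P_x$ and write $\EE=\EE(P_x,M)$.

\emph{Step 1: a filtration of $\EE$.} Let $\EE^j\subseteq\EE$ consist of the sections that vanish on $F_j(x,y)$ at all points $y$ where $d_1,\dots,d_g$ are distinct. These points are dense, and
\[
\EE=\EE^0\supseteq\EE^1\supseteq\dots\supseteq\EE^g=0.
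\]
In the notation of Lemma \ref{local}, a germ $\varphi$ at the point $O\in X$ satisfies
\begin{equation}\label{germ}
\varphi\in\EE^j\iff\varphi(e_p)=0\text{ for all }p\in O\text{ with }\nu(p)<j.
\end{equation}
Indeed, these $e_p$ belong to $F_j(x,y_p)$. Conversely, they generate $F_m$ for the least gap $m\geq j$ of $O$, and $F_m$ contains $F_j$ wherever the latter is defined.

Let $\LL'_j$ be the direct image, under $B^{\ast}_j\hookrightarrow V$, of the local system $\Hom_k(F_{j+1}/F_j,M)$. Its support lies in $\{\nu\leq j\}$. Since the sets \eqref{convex} are convex and nonempty, its restriction to $B_j$ is a local system. Let $\LL_j\subseteq\LL'_j$ be the subsheaf of sections whose germs vanish on $\{\nu<j\}$. This is the extension by zero of $\LL'_j|_{B_j}$.

Restriction to $F_{j+1}/F_j$ gives a map $\EE^j\to\pi_{\ast}\LL'_j$ with kernel $\EE^{j+1}$. We claim that it induces an isomorphism
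\begin{equation}\label{graded}
\EE^j/\EE^{j+1}\cong\pi_{\ast}\LL_j.
\end{equation}
We compare the two subsheaves of $\pi_{\ast}\LL'_j$ at an orbit $O$. If $j$ is not a gap of $O$, then $O\cap B_j=\emptyset$, and both stalks vanish by \eqref{germ}. If $j$ is a gap of $O$, then $\nu<j$ near each $p\in O$ with $\nu(p)<j$. So the stalks of $\pi_{\ast}\LL'_j$ and $\pi_{\ast}\LL_j$ coincide, and evaluation on the $e_p$ identifies them with $\bigoplus_{\nu(p)=j}M(y_p)$. The stalk of $\EE^j$ maps onto this sum by Lemma \ref{local} and \eqref{germ}. This proves \eqref{graded}.

\emph{Step 2: only the last zone contributes.} Since $\pi$ is finite,
\[
\Ho^{\ast}_c(X,\EE^j/\EE^{j+1})=\Ho^{\ast}_c(B_j,\LL_j).
\]
Consider the projection $B_j\to V/\RR x$. On a line $\{y+tx\mid t\in\RR\}$, each condition $\lambda_w<0$ has the form $t<t_w$, because $\lambda_w(x)>0$. So for $j<g-1$ every fiber of the projection is either empty or an interval $[a,b)$ with $-\infty<a<b\leq\infty$. A local system on such an interval has no cohomology with compact supports. By proper base change, $\Ho^{\ast}_c(B_j,\LL_j)=0$ for $j<g-1$.

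The last zone $B_{g-1}=B^{\ast}_{g-1}$ is open and convex, and it contains $-x$. Therefore $\Ho^q_c(X,\EE)=0$ for $q\neq2n$, and the complex orientation of $V$ gives
\begin{equation}\label{top}
\Ho^{2n}_c(X,\EE)=\Hom_k\bigl(P_x(-x)/F_{g-1}(x,-x),\,M(-x)\bigr).
\end{equation}

\emph{Step 3: the map $\theta$.} Let $h_x$ be the half turn $u\mapsto e^{\sqrt{-1}u}x$ from $x$ to $-x$, with $u$ increasing. We claim that it generates $P_x(-x)/F_{g-1}(x,-x)$. Stop it at a point $y_1\in B_{g-1}$ shortly before its end. The truncated path is homotopic in $\mathbb{C}^{\times}x\subseteq V^{\circ}$ to $[x,y_1]$. Transport to a general pair $(x,y)$ with $y$ near $y_1$ turns it into $[x,y]$. This is the longest segment of $(x,y)$, so the claim follows from Lemma \ref{flag}.

For $v\in M(x)=\Hom(P_x,M)$, let $\theta(v)$ be the element of \eqref{top} that sends $h_x$ to the transport of $v$ along $h_x$. Then $\theta$ is an isomorphism, natural in $M$.

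Explicitly, $\theta(v)$ is obtained from the orientation class of any sufficiently small ball around $-x$, multiplied by the section of $\EE$ on that ball which kills $F_{g-1}$ and has the prescribed value on $h_x$. By Lemma \ref{flag} this description is locally constant in $x$. It is also unchanged when $x$ is replaced by $wx$. Hence $\theta$ commutes with the isomorphisms $P_{x'}\to P_x$ given by paths. These span $\Hom(P_{x'},P_x)$, so $\theta$ is natural in $P_x$. It therefore extends to direct summands of finite sums of the $P_x$, that is, to all finite projective $P$. No choice remains in the construction, so it is compatible with unitary isomorphisms. \qed

\section{Proof of Theorem \ref{main}}
\subsection{Purity}
We again allow $V^W\neq0$. Let $X_i\subseteq X$ be the image of the set of points whose stabilizer has rank at least $i$. It is closed, $X_r=V^W$, and $X_i=\emptyset$ for $i>r$. Put $Y_i=X_i\setminus X_{i+1}$.

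\begin{Prop}\label{purity}
Let $P$ be finite and projective, put $\EE=\EE(P,M)$, and let $U\subseteq X$ be open. Then $\Ho^q_{X_i}(U,\EE)=0$ for $q<2i$, and
\[
\Ho^{2i}_{X_i}(U,\EE)\cong\Gamma(U\cap Y_i,\EE|_{Y_i}),
\]
naturally in $P$, $M$ and $U$.
\end{Prop}

\begin{proof}
Let $\pi(p)\in Y_i$ and put $L=V^{W_p}$. Near $\pi(p)$, the pair $(X,X_i)$ is $(L\times L^{\perp}/W_p,\,L\times\{0\})$, and $\EE$ is pulled back from the sheaf $\EE(\Res_pP,\Res_pM)$ on $L^{\perp}/W_p$. The object $\Res_pP$ is projective by Lemma \ref{local}. Apply Proposition \ref{crucial} to $W_p$ acting on $L^{\perp}$. It shows that the local cohomology sheaves of $\EE$ along $Y_i$ vanish except in degree $2i$, where $\theta$ identifies them locally with $\EE|_{Y_i}$. Two of these charts differ by a translation along $L$ and an element of $W$, so the identifications glue. Thus
\begin{equation}\label{stratum}
\Ho^q_{Y_i}(U\setminus X_{i+1},\EE)\cong\Ho^{q-2i}(U\cap Y_i,\EE|_{Y_i}).
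\end{equation}
Now consider the exact sequence
\[
\Ho^q_{X_{i+1}}(U,\EE)\to\Ho^q_{X_i}(U,\EE)\to\Ho^q_{Y_i}(U\setminus X_{i+1},\EE)\to\Ho^{q+1}_{X_{i+1}}(U,\EE).
\]
By descending induction on $i$, the outer terms vanish for $q\leq2i$.
\end{proof}

Restriction of sections to $Y_i$ now gives a natural map
\[
t_i:\Gamma(U,\EE)\to\Ho^{2i}_{X_i}(U,\EE).
\]

\subsection{The classes $c_i$}
Recall the sheaf $\FF M$ of $\HA$-modules from \S\ref{sheaf}. By Lemma \ref{local}, it is an exact functor of $M$. Let $K_i(U,M)$ be the complex of sections over $U$, supported in $X_i$, of the Godement resolution of $\FF M$. Its terms are $k$-linear exact functors of $M$. It has no cohomology below degree $2i$, so the terms of the truncation $\tau_{\geq2i}K_i(U,M)$ are also exact in $M$, by repeated use of the nine lemma.

For $U=X$, or $U$ the image of a small ball, we obtain a diagram of complexes
\begin{equation}\label{zigzag}
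\begin{split}
\Gamma(U,\FF M)[-2i]\xrightarrow{t_i}\tau_{\geq2i}K_i(U,M)&\xleftarrow{\sim}K_i(U,M)\\
&\longrightarrow K_0(U,M)\xleftarrow{\sim}\Gamma(U,\FF M).
\end{split}
\end{equation}
The marked arrows are quasi-isomorphisms by Proposition \ref{purity} and \eqref{cone}.

\begin{Def}
Let $c_i(M):M\to M[2i]$ be the morphism in the derived category defined by \eqref{zigzag} for $U=X$.
\end{Def}

Since \eqref{zigzag} consists of $k$-linear exact functors, it applies to modules over $\HA\otimes_k\Lambda$ for any $k$-algebra $\Lambda$, and to bounded below complexes of them. So $c_i$ is a natural transformation $\mathrm{id}\to[2i]$ on $D^{+}(\HA\otimes_k\Lambda)$. It commutes with shifts and with restriction of scalars in $\Lambda$. In particular,
\begin{equation}\label{central}
c_i(M)\circ f=f\circ c_i(N)\qquad\text{for }f\in\Ext^{\ast}_{\HA\otimes\Lambda}(N,M).
\end{equation}
By naturality in $P$, it is compatible with a change of the base point $x$.

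Taking $\Lambda=\HA^{\op}$ and $M=\HA$, we get the classes $c_i=c_i(\HA)\in\HH^{2i}(\HA)$ of Theorem \ref{main}. They commute with each other by \eqref{central}. We write $c_i^p$ for the same construction applied to $W_p$. It vanishes if $i$ exceeds the rank of $W_p$.

\begin{Lem}\label{restriction}
For every $\HA\otimes\Lambda$-module $M$ and every $p\in V$, we have $\Res_pc_i(M)=c_i^p(\Res_pM)$ in $D^{+}(\HA_p\otimes\Lambda)$.
\end{Lem}

\begin{proof}
Let $D$ be a small ball around $p$, put $U=\pi(D)$, and take $x\in D^{\circ}$. On $U$, the sets $X_i$ and the maps $t_i$ are the same for $W$ and for $W_p$. Let $P'_x\in\CC(W_p)$ be the analog of $P_x$. The natural map $P'_x\to\Res_pP_x$ induces a map
\[
\EE(P_x,M)|_U\to\EE(P'_x,\Res_pM)|_U.
\]
It is $\HA_p\otimes\Lambda$-linear, and it commutes with $t_i$ by naturality in $P$. Hence the diagram \eqref{zigzag} for $(W,X)$ maps to the diagram for $(W_p,U)$. So does the diagram for $(W_p,V/W_p)$, by restriction. Both maps are the identity of $M$ at the two ends. Thus the three diagrams define the same morphism.
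\end{proof}

\subsection{Induction on the rank}
Let $S$ be the graded polynomial ring over $k$ on symbols $c_1,\dots,c_r$. It is noetherian. Put $\HA^e=\HA\otimes_k\HA^{\op}$. Since $\HA$ is free over $k$, we have $\HH^{\ast}(\HA,M)=\Ext^{\ast}_{\HA^e}(\HA,M)$. We prove (1) by induction on $r$. If $r=0$, then $\HA=k$ and $\HH^{\ast}(\HA,M)=M$.

Let $r\geq1$ and let $M$ be a finite bimodule. For $p\notin V^W$, Shapiro's lemma gives
\begin{equation}\label{shapiro}
\Ext^{\ast}_{\HA^e}\bigl(\HA,\Hom_{\HA_p}(\HA,M)\bigr)\cong\Ext^{\ast}_{\HA_p\otimes\HA^{\op}}(\HA,M)\cong\HH^{\ast}(\HA_p,M).
\end{equation}
The first isomorphism uses that $\HA$ is free over $\HA_p$. For the second, apply $-\otimes_{\HA_p}\HA$ to the bar resolution of $\HA_p$. By Lemma \ref{restriction} and \eqref{central}, the action of $c_i$ on the middle term is composition with $c_i^p(M)$. On the last term it is therefore the action of the Hochschild class $c_i^p$. By induction, \eqref{shapiro} is a finitely generated $S$-module.

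The sheaf $\FF M$ is constant on $X_r=V^W$, with fiber $M$. By \eqref{stratum}, $t_r$ thus identifies $R\Gamma_{X_r}(X,\FF M)$ with $M[-2r]$. On $X\setminus X_r=V^W\times\RR_{>0}\times\Sigma/W$ the sheaf is pulled back from the last factor. So the triangle of local cohomology is a triangle of complexes of bimodules
\begin{equation}\label{triangle}
M[-2r]\xrightarrow{c_r(M)}M\longrightarrow C^{\bullet}(M)\longrightarrow M[1-2r].
\end{equation}
The complex $C^{\bullet}(M)$ is bounded, and its terms are finite sums of bimodules $\Hom_{\HA_p}(\HA,M)$ with $p\notin V^W$. Since $S$ is noetherian, \eqref{shapiro} shows that $\Ext^{\ast}_{\HA^e}(\HA,C^{\bullet}(M))$ is finitely generated over $S$. By \eqref{triangle} and \eqref{central}, it has
\[
\HH^{\ast}(\HA,M)/c_r\HH^{\ast}(\HA,M)
\]
as a submodule, so this quotient is finitely generated too. Lifts of its homogeneous generators generate $\HH^{\ast}(\HA,M)$, by induction on the degree. This proves (1).

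For (2), use the isomorphism $\Ext^{\ast}_{\HA}(N,M)\cong\HH^{\ast}(\HA,\Hom_k(N,M))$. The $k$-linear functors in \eqref{zigzag} commute with $\Hom_k(N,-)$, because $N$ is finite and projective over $k$. So the action of $c_i$ on the left side is composition with $c_i(M)$. \qed

\section{Consequences}\label{conseq}
In this section $k$ is a field, $r\geq1$, and all modules are finite. We use that $\HA$ is self-injective. This follows from~\cite{CCPP}, and also from Proposition \ref{crucial}: the group $\Ho^{2n}_c(X,\FF M)=\Ho^{2n}_c(X^{\circ},\FF M)$ is the module of coinvariants $\Hom_k(\HA,k)\otimes_{\HA}M$, so taking $M=\HA$ gives $\Hom_k(\HA,k)\cong\HA$ as right modules.

\subsection{Support varieties}
Let $\supp_W(M)\subseteq\operatorname{Spec}S=\mathbb{A}^r$ be the support of the $S$-module $\Ext^{\ast}_{\HA}(M,\HA/\rad\HA)$. It contains the support of $\Ext^{\ast}_{\HA}(M,N)$ for every $N$. If $W_p$ has rank $r'$, we regard supports for $W_p$ as subsets of $\{c_i=0\text{ for }i>r'\}\subseteq\mathbb{A}^r$. The complexity of $M$ is the least integer $d\geq0$ such that the $q$-th term of its minimal projective resolution has dimension $O(q^{d-1})$.

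\begin{Cor}\label{support}
Let $M$ be an $\HA$-module.
\begin{enumerate}
\item If $M\neq0$, its complexity equals $\dim\supp_W(M)$, and so is at most $r$.
\item $M$ is projective if and only if $\Ext^q_{\HA}(M,M)=0$ for all large $q$.
\item $\supp_W(M)\cap\{c_r=0\}=\bigcup_{p\notin V^W}\supp_{W_p}(\Res_pM)$.
\item If $\Res_pM$ is projective for all $p\notin V^W$, then the syzygy $\Omega^{2r}M$ is isomorphic to $M$ up to projective summands.
\end{enumerate}
\end{Cor}

\begin{proof}
(1) The minimal resolution grows at the same rate as $\Ext^{\ast}_{\HA}(M,\HA/\rad\HA)$, which is a finitely generated graded $S$-module.

(2) If the groups vanish, then each $c_i(M)$ is nilpotent. So $\Ext^{\ast}_{\HA}(M,\HA/\rad\HA)$ is finite dimensional, and $M$ has finite projective dimension. As $\HA$ is self-injective, $M$ is projective. The converse is clear.

(3) For every $\HA_p$-module $N'$, the isomorphism
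\[
\Ext^{\ast}_{\HA}(M,\Hom_{\HA_p}(\HA,N'))\cong\Ext^{\ast}_{\HA_p}(\Res_pM,N')
\]
is $S$-linear by Lemma \ref{restriction}. This gives the inclusion $\supseteq$. Put $N=\HA/\rad\HA$ and $E=\Ext^{\ast}_{\HA}(M,N)$. The left side of (3) is the support of $E/c_rE$. By the triangle \eqref{triangle} for the module $N$, this quotient embeds in $\Ext^{\ast}_{\HA}(M,C^{\bullet}(N))$, whose support lies in the right side.

(4) Coinduction preserves injective modules, so all $C^j(M)$ in Theorem \ref{sphere} are projective.
\end{proof}

Parts (1) and (2) are the usual consequences of finite generation (see~\cite{EHSST}), and (3) is a parabolic analog of Quillen's stratification~\cite{Qui}. The bound $r$ is attained by the trivial module of the Weyl group of type $B_r$ in characteristic $2$.

Brundan-Kleshchev identified the blocks of Ariki-Koike algebras with $q\neq1$, whose cyclotomic parameters are powers of $q$, with cyclotomic quiver Hecke algebras of type $A$~\cite{BK}. These algebras therefore have finitely generated cohomology as well.

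\subsection{An example}
The largest algebra treated in~\cite{Tsu} is that of $G_{19}$. It has generators $s,t,u$ with $stu=tus=ust$, which satisfy polynomials of degrees $2,3,5$, and its dimension is $3600$. Here $r=2$. For all parameters, its Hochschild cohomology is a finite module over two classes, of degrees $2$ and $4$, and minimal projective resolutions grow at most linearly. If the three polynomials are separable, then the proper parabolic subalgebras are semisimple. Corollary \ref{support}(4) then says that every indecomposable non-projective module is periodic, with period dividing $4$.

\begin{thebibliography}{EHSST}
\bibitem[AB]{AB} D.~Allcock and T.~Basak, Geometric generators for braid-like groups, Geom. Topol. 20 (2016), 747--778.
\bibitem[BEM]{BEM} D.~Benson, K.~Erdmann and A.~Mikaelian, Cohomology of Hecke algebras, Homology Homotopy Appl. 12 (2010), 353--370.
\bibitem[BK]{BK} J.~Brundan and A.~Kleshchev, Blocks of cyclotomic Hecke algebras and Khovanov-Lauda algebras, Invent. Math. 178 (2009), 451--484.
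\bibitem[BMR]{BMR} M.~Brou\'e, G.~Malle and R.~Rouquier, Complex reflection groups, braid groups, Hecke algebras, J. Reine Angew. Math. 500 (1998), 127--190.
\bibitem[CC]{CC} E.~Chavli and M.~Chlouveraki, The freeness and trace conjectures for parabolic Hecke subalgebras, arXiv:2007.11535.
\bibitem[CCPP]{CCPP} E.~Chavli, M.~Chlouveraki, G.~Pfeiffer and K.~Psaromiligkos, The BMM symmetrising trace conjecture holds for all complex reflection groups, arXiv:2611.21912.
\bibitem[EHSST]{EHSST} K.~Erdmann, M.~Holloway, N.~Snashall, \O.~Solberg and R.~Taillefer, Support varieties for selfinjective algebras, K-Theory 33 (2004), 67--87.
\bibitem[Eve]{Eve} L.~Evens, The cohomology ring of a finite group, Trans. Amer. Math. Soc. 101 (1961), 224--239.
\bibitem[HKTY]{HKTY} K.~Honda, R.~Krutowski, Y.~Tian and T.~Yuan, Morse theory of loop spaces and Hecke algebras, arXiv:2503.07543.
\bibitem[Kat]{Kat} S.~Kato, Duality for representations of a Hecke algebra, Proc. Amer. Math. Soc. 119 (1993), 941--946.
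\bibitem[KS]{KS} M.~Kashiwara and P.~Schapira, Sheaves on Manifolds, Springer, 1990.
\bibitem[Lin]{Lin} M.~Linckelmann, Finite generation of Hochschild cohomology of Hecke algebras of finite classical type in characteristic zero, Bull. Lond. Math. Soc. 43 (2011), 871--885.
\bibitem[LS]{LS} M.~Linckelmann and S.~Schroll, A two-sided $q$-analogue of the Coxeter complex, J. Algebra 289 (2005), 128--134.
\bibitem[Mar]{Mar} I.~Marin, The freeness conjecture for Hecke algebras of complex reflection groups, and the case of the Hessian group $G_{26}$, arXiv:1210.5632.
\bibitem[Mat]{Mat} A.~Mathas, A $q$-analogue of the Coxeter complex, J. Algebra 164 (1994), 831--848.
\bibitem[NX]{NX} D.~Nakano and Z.~Xiang, Support varieties for Hecke algebras, Homology Homotopy Appl. 21 (2019), 59--82.
\bibitem[Qui]{Qui} D.~Quillen, The spectrum of an equivariant cohomology ring I, II, Ann. of Math. 94 (1971), 549--602.
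\bibitem[Tsu]{Tsu} S.~Tsuchioka, BMR freeness for icosahedral family, arXiv preprint, October 2017.
\bibitem[Ven]{Ven} B.~Venkov, Cohomology algebras for some classifying spaces, Dokl. Akad. Nauk SSSR 127 (1959), 943--944.
\end{thebibliography}

\end{document}
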